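\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bV}{\mathbf V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cl}{\mathrm{cl}}
\renewcommand{\Pr}{\mathbb P}
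\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\bias}{bias}

\title{Testing correlation with classical polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In low characteristic, the Gowers $U^{d+1}$-norm does not measure correlation with classical polynomials of degree $d$. We show that a different system of linear forms does. For every prime $p$ and every $d$ we construct a fixed system whose average on a bounded function $f\colon\F_p^n\to\C$ is non-negligible if and only if $f$ correlates with a classical polynomial of degree at most $d$. Thus every Reed--Muller code of fixed order over a prime field has a test in the high-error regime whose number of queries depends neither on $n$ nor on the correlation. This was open even for cubic polynomials over $\F_2$, and in that case we obtain polynomial bounds. We also classify, in every characteristic, the families closed under affine maps whose correlation can be tested by averages over linear forms.
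\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $V$ be a finite-dimensional vector space over $\F_p$. For $f\colon V\to\C$ write
\[\|f\|_{\cl,d}=\max_P|\E_{x\in V}f(x)e_p(-P(x))|,\]
where $P$ runs over the classical polynomials $V\to\F_p$ of degree at most $d$. This is a global quantity, and much of the appeal of the Gowers norms is that they give local access to it. If $d<p$ and $|f|\le1$, then by work of Bergelson, Tao, and Ziegler \cite{BTZ10,TZ10}, $\|f\|_{\cl,d}$ is non-negligible exactly when $\|f\|_{U^{d+1}}$ is. The latter is determined by the values of $f$ on a random configuration of $2^{d+1}$ points. Samorodnitsky \cite{Sam07} proved the same equivalence for $p=d=2$, which gives a test for the quadratic Reed--Muller code at distances close to $1/2$.

For larger $d$ the equivalence breaks down. Green and Tao \cite{GT09} and Lovett, Meshulam, and Samorodnitsky \cite{LMS11} found functions on $\F_2^n$ of large $U^4$-norm that correlate with no classical cubic. Tao and Ziegler \cite{TZ12} then showed that the Gowers norms measure correlation with the larger class of non-classical polynomials. Berger, Sah, Sawhney, and Tidor \cite{BSST22} located the threshold: the $U^{d+1}$-norm detects classical polynomials of degree $d$ when $d\le p$, and fails to do so whenever $d\ge p+1$.

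These results rule out one test, but they do not say whether some other test succeeds. Can a fixed number of queries distinguish non-negligible from negligible correlation with classical polynomials? The number of queries must not depend on the size of the correlation; if it may, the general estimation theorem of \cite{HL13} applies. Hatami and Lovett \cite{HL14} formalized this notion of correlation testing. They proved that when $p\ge q-1$, the Gowers norms are essentially the only $q$-query correlation tests for affine-invariant properties. Over small fields the question has, to our knowledge, remained open even for cubic polynomials over $\F_2$; see the open problems in \cite{HHL19}.

We answer it affirmatively for all $p$ and $d$. Let $\Aff(W,V)$ be the space of affine maps $W\to V$. Given a finite-dimensional space $W$ and disjoint sets $S^+,S^-\subseteq W$, we call
\[\Lambda(f)=\E_{t\in\Aff(W,V)}\prod_{w\in S^+}f(t(w))\prod_{w\in S^-}\overline{f(t(w))}\]
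a \textbf{linear forms average} with $|S^+|+|S^-|$ queries. The data $W,S^+,S^-$ do not depend on $V$. The $2^{d+1}$-th power of the $U^{d+1}$-norm is an example.

\begin{theorem}\label{thm:main}
For every prime $p$ and integer $d\ge1$ there is a linear forms average $T$, with $q=q(p,d)$ queries, such that the following hold for every $V$ and every $1$-bounded $f\colon V\to\C$.
\begin{enumerate}
\item[(i)] $T(f)$ is real and $T(f)\ge\|f\|_{\cl,d}^q$.
\item[(ii)] For every $\delta>0$ there is $\epsilon=\epsilon(p,d,\delta)>0$ such that $T(f)\ge\delta$ implies $\|f\|_{\cl,d}\ge\epsilon$.
\end{enumerate}
\end{theorem}

So the inverse theorem does hold with classical polynomials in every characteristic, once the parallelepiped is replaced by a suitable configuration. In the language of codes, the test is a single random parity check.

\begin{corollary}\label{cor:RM}
Let $W,S^+,S^-$ define $T$. Given $F\colon V\to\F_p$, choose $t\in\Aff(W,V)$ uniformly and accept if $\sum_{w\in S^+}F(t(w))=\sum_{w\in S^-}F(t(w))$. This test always accepts classical polynomials of degree at most $d$. If $F$ agrees with such a polynomial on a fraction $1/p+\epsilon$ of $V$, with $\epsilon>0$, it accepts with probability at least $1/p+\epsilon^q$. If it accepts with probability at least $1/p+\delta$, with $\delta>0$, then $F$ agrees with such a polynomial on a fraction at least $1/p+\epsilon'(p,d,\delta)$ of $V$, where $\epsilon'>0$.
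\end{corollary}

In the first case not covered by the Gowers norms, we combine our construction with the recent $U^4$-inverse theorem of Green and Peluse \cite{GP26} to get polynomial bounds in both directions.

\begin{theorem}\label{thm:cubic}
For $p=2$ and $d=3$, Theorem~\ref{thm:main} holds with $\epsilon=(\delta/2)^C$ for $0<\delta\le1$, where $C$ is an absolute constant.
\end{theorem}

Our method also determines what else can be tested. A \textbf{family} $\cD$ assigns to each $V$ a set $\cD(V)$ of $1$-bounded functions, in such a way that $g\circ t\in\cD(U)$ whenever $g\in\cD(V)$ and $t\in\Aff(U,V)$. Put $\|f\|_\cD=\sup_{g\in\cD(V)}|\langle f,g\rangle|$, with $\sup\emptyset=0$. Two families $\cD,\cD'$ are \textbf{equivalent} if $\|f_n\|_\cD\to0\iff\|f_n\|_{\cD'}\to0$ for all sequences of $1$-bounded functions $f_n\colon V_n\to\C$. We call $\cD$ \textbf{testable} if there are linear forms averages $\Lambda_1,\ldots,\Lambda_m$ with the following property: for each $\epsilon>0$ there is $\eta>0$ such that any $1$-bounded $f,f'$ with $\|f\|_\cD\ge\epsilon$ and $\|f'\|_\cD\le\eta$ satisfy $\max_i|\Lambda_i(f)-\Lambda_i(f')|\ge\eta$.

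A \textbf{polynomial class} of degree $d$ assigns to each $V$ a group $\cC(V)$ of non-classical polynomials $V\to p^{-d}\Z/\Z$ of degree at most $d$, again compatibly with composition with affine maps. (The restriction on values only constrains the constant term.) We regard $\cC$ as the family of phases $e(P)$ with $P\in\cC(V)$. The classical polynomials of degree at most $d$ are an example.

\begin{theorem}\label{thm:classification}
For every prime $p$ and every family $\cD$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\cD$ is testable.
\item[(b)] There is $d\ge1$ such that $\|f_n\|_{U^{d+1}}\to0$ implies $\|f_n\|_\cD\to0$ for $1$-bounded $f_n$.
\item[(c)] $\cD$ is equivalent to a finite union of polynomial classes.
\end{enumerate}
\end{theorem}

This is a counterpart of the classification in \cite{HL14} with no restriction relating $p$ to the number of queries. Our notion of testability is modeled on their strong correlation testability. We assume closure under all affine maps, whereas they assume it only for invertible maps and the addition of dummy variables.

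It is not hard to find configurations that distinguish classical from non-classical polynomials. For instance, every classical cubic on $\F_2^6$ sums to zero over the $28$ solutions of $x_1x_2+x_3x_4+x_5x_6=1$, while the non-classical cubic $(|x_1||x_2|+|x_3||x_4|+|x_5||x_6|-1)/4$ is non-zero at exactly one of them. The difficulty is that the average of $f$ over such a configuration has no reason to be positive, so a classical component of $f$ may be lost to cancellation. We obtain positivity by replacing the usual derivative with the operation
\[F\longmapsto\Big(t\mapsto\prod_{l=1}^\ell F(z_l+t\circ A_l)\Big),\]
which acts on functions of an affine map and in which the shifts $z_l$ are independent and uniform. Whatever the affine maps $A_l$ are, this raises the mean of $F$ to the power $\ell$ on average. We choose the $A_l$ by a duality argument so that the degree of every classical phase drops by one, while non-classical polynomials can still isolate a single point of the resulting configuration. Applying $d$ such operations gives $T$.

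The construction uses compactness and gives no bound on $q$. In general we also obtain no explicit bound on $\epsilon$, since we rely on the qualitative results of \cite{TZ12}. We expect Theorem~\ref{thm:cubic} to be typical.

\begin{conjecture}
For all $p$ and $d$, Theorem~\ref{thm:main} holds with $\epsilon=(\delta/2)^{O_{p,d}(1)}$.
\end{conjecture}

\medskip

\textbf{Structure of the paper:} Section~\ref{sec:background} collects the results that we quote, and Section~\ref{sec:equidistribution} puts the equidistribution theory of non-classical polynomials in the form that we need. The main construction is in Section~\ref{sec:isolating}. Theorem~\ref{thm:main} and Corollary~\ref{cor:RM} are proved in Section~\ref{sec:test}, Theorem~\ref{thm:cubic} in Section~\ref{sec:cubic}, and Theorem~\ref{thm:classification} in Section~\ref{sec:classification}.

\medskip

\textbf{Notation:} The letters $U,V,W$ denote finite-dimensional $\F_p$-vector spaces. Let $\U_k=p^{-k}\Z/\Z$. For $x\in\F_p$, $|x|$ is its representative in $\{0,\ldots,p-1\}$, and $x\mapsto|x|/p$ identifies $\F_p$ with $\U_1$. Put $e(\theta)=e^{2\pi i\theta}$, $e_p(x)=e(|x|/p)$, and $\langle f,g\rangle=\E f\overline g$. A function is $1$-bounded if its values have modulus at most $1$.

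\section{Background on non-classical polynomials}\label{sec:background}

Write $\Delta_hP(x)=P(x+h)-P(x)$. For $G\le\R/\Z$, let $\Poly_{\le r}(V\to G)$ be the group of maps $P\colon V\to G$ annihilated by every composition of $r+1$ operators $\Delta_h$. Its elements are the \textbf{polynomials} of degree at most $r$, and those with values in $\U_1$ are \textbf{classical}.

\begin{lemma}[{\cite[Lemma 1.7]{TZ12}}]\label{lem:basic}
The elements of $\Poly_{\le r}(\F_p^n\to\R/\Z)$ are exactly the maps
\[x\longmapsto\theta+\sum_{k\ge0}\ \sum_{\substack{\alpha\in\{0,\ldots,p-1\}^n\\0<\alpha_1+\cdots+\alpha_n\le r-k(p-1)}}\frac{c_{\alpha,k}|x_1|^{\alpha_1}\cdots|x_n|^{\alpha_n}}{p^{k+1}}\]
with $\theta\in\R/\Z$ and $c_{\alpha,k}\in\{0,\ldots,p-1\}$, and these coefficients are unique. Multiplication by $p$ maps the polynomials of degree at most $r$ onto those of degree at most $\max(r-p+1,0)$.
\end{lemma}

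If $P$ has degree at most $r\ge1$, then $D^rP(h_1,\ldots,h_r)=\Delta_{h_1}\cdots\Delta_{h_r}P$ is an $\F_p$-valued multilinear form. The \textbf{bias} of a multilinear form $\sigma$ is
\[\bias\sigma=\E\,e_p(\sigma(h_1,\ldots,h_r))=\Pr\big(\sigma(h_1,\ldots,h_{r-1},\cdot)=0\big).\]
The Gowers norm is given by $\|f\|_{U^r}^{2^r}=\E_{x,h_1,\ldots,h_r}\partial_{h_1}\cdots\partial_{h_r}f(x)$, where $\partial_hf(x)=f(x+h)\overline{f(x)}$. We use two standard consequences of the Cauchy--Schwarz inequality; the second is the generalized von Neumann inequality of \cite{GT10}.

\begin{lemma}\label{lem:CS}
\begin{enumerate}
\item[(a)] Let $\Psi$ be a polynomial of degree at most $r\ge1$ on $V$, let $H_1,\ldots,H_r\le V$, and let $g$ be $1$-bounded and invariant under translation by $H_1$. Then $|\E\,g\,e(\Psi)|^{2^r}\le\bias(D^r\Psi|_{H_1\times\cdots\times H_r})$.
\item[(b)] Let $w_0\in S\subseteq W$. Suppose that $\lambda_1,\ldots,\lambda_{d+1}\in\Aff(W,\F_p)$ all equal $1$ at $w_0$, and that every other point of $S$ is a zero of one of them. If $f_w$ is $1$-bounded for $w\ne w_0$, then $|\E_{t\in\Aff(W,V)}\prod_{w\in S}f_w(t(w))|\le\|f_{w_0}\|_{U^{d+1}}$.
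\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Cauchy--Schwarz along the cosets of $H_1,\ldots,H_r$ in turn; the first application removes $g$. For (b), replace $t$ by $t+\sum_i\lambda_ih_i$ with $h_i\in V$ uniform, and apply Cauchy--Schwarz in each $h_i$.
\end{proof}

As in \cite{TZ12}, we work with ultralimits. Fix a non-principal ultrafilter on $\mathbb N$, and let $\bV$ be the ultraproduct of a sequence of spaces $V_n$. A \textbf{limit function} on $\bV$ is the ultralimit of a sequence of functions on the $V_n$. Limit polynomials, limit affine maps, and the sets $\cC(\bV)$ and $\cD(\bV)$ are defined in the same way. Expectations, probabilities, norms, and biases on $\bV$ mean the ultralimits of the corresponding bounded sequences, so they are ordinary numbers.

Let $\cP_r$ be the group of limit polynomials of degree at most $r$ that vanish at $0$. By Lemma~\ref{lem:basic} they take values in the finite group $\U_r$. For $r\ge1$, let $\cB_r\le\cP_r$ consist of the elements of \textbf{bounded rank}, meaning those that are functions of finitely many elements of $\cP_{r-1}$. Since $p\cP_r\subseteq\cP_{r-1}\subseteq\cB_r$, the quotient $\cP_r/\cB_r$ is an $\F_p$-vector space.

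We need the three main results of Tao and Ziegler: the inverse theorem, the equivalence of rank and analytic rank, and the exact roots theorem. They are the statements called $\mathrm{GI}$, $\mathrm{GIP}$, and $\mathrm{ER}$ in \cite{TZ12}; the last is summarized as ``division by $p$'' in Section~2 there.

\begin{theorem}[\cite{TZ12}]\label{thm:TZ}
Let $r\ge1$.
\begin{enumerate}
\item[(a)] For every $\delta>0$ there is $\epsilon>0$ such that every $1$-bounded limit function $f$ with $\|f\|_{U^{r+1}}>\delta$ has $|\langle f,e(P)\rangle|\ge\epsilon$ for some $P\in\cP_r$.
\item[(b)] An element $P\in\cP_r$ lies in $\cB_r$ if and only if $\bias D^rP>0$.
\item[(c)] Every element of $\cB_r$ equals $pQ$ for some $Q\in\cB_{r+p-1}$.
\end{enumerate}
\end{theorem}

The next fact also comes from \cite{TZ12}. We include a short proof.

\begin{lemma}\label{lem:timesp}
If $r>p$, then $p\cB_r\subseteq\cB_{r-p+1}$.
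\end{lemma}

\begin{proof}
Let $P\in\cB_r$ and $r'=r-p+1\ge2$. Expanding $(1+\Delta_h)^p=1$ and using $\deg(pP)\le r'$ gives
\[D^{r'}(pP)(h_1,\ldots,h_{r'})=-D^rP(h_1,\ldots,h_1,h_2,\ldots,h_{r'}),\]
with $h_1$ repeated $p$ times. A multilinear form whose bias is bounded below has bounded partition rank \cite{Jan20,Mil19}. That is, $D^rP$ is a sum of finitely many products of two multilinear forms in complementary non-empty sets of variables. From each product take the factor that omits the last variable. After the substitution above, these factors are finitely many polynomials of bounded degree in $(h_1,\ldots,h_{r'-1})$, all vanishing at the origin. By Warning's second theorem, their common zeros have positive density. At each common zero $D^{r'}(pP)(h_1,\ldots,h_{r'-1},\cdot)=0$, so Theorem~\ref{thm:TZ}(b) applies.
\end{proof}

\section{Equidistribution}\label{sec:equidistribution}

The results of this section are variants of the regularity lemma of \cite{TZ12} and the equidistribution theorems of \cite{BFHHL13,HHL16}. We give proofs because we need the exact limiting distributions.

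Fix $d\ge1$. Put $k_1=0$ and $k_j=\lfloor(d-j)/(p-1)\rfloor$ for $2\le j\le d$. For $1\le j\le d$ and $0\le s\le k_j$ define
\[G_j=\U_{k_j+1},\qquad r_j(s)=j+(k_j-s)(p-1),\qquad\cQ_j(V)=\Poly_{\le r_j(0)}(V\to G_j).\]
Note that $r_j(0)\le d$. If $\phi\in\cQ_j(V)$, then $p^s\phi$ has degree at most $r_j(s)$. In particular $p^{k_j}\phi$, which we call the \textbf{base} of $\phi$, is classical of degree at most $j$.

\begin{definition}
Let $(P_i)_{i\in I}$ be limit polynomials with \textbf{levels} $j(i)\in[d]$, where $P_i\in\cQ_{j(i)}(\bV)$ and $P_i(0)=0$. We call this a \textbf{regular system} if, for each $j$, the bases of the members of level $j$ are linearly independent in $\cP_j/\cB_j$. It is \textbf{complete} if every element of $\cP_d$ is a function of finitely many $P_i$.
\end{definition}

For $r\in[d]$, let $\cM_r$ be the list of all multiples $p^sP_i$ with $r_{j(i)}(s)=r$.

\begin{lemma}\label{lem:regular}
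For every regular system and every $r\in[d]$, the list $\cM_r$ is linearly independent in $\cP_r/\cB_r$. Every regular system extends to a complete regular system.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}, every classical element of $\cP_j$ is the base of an element of $\cQ_j(\bV)$ vanishing at $0$. We may therefore extend the system so that, for each $j$, the bases of level $j$ form a basis for the image of the classical polynomials in $\cP_j/\cB_j$. We show by induction on $r$ that $\cM_r$ is then a basis of $\cP_r/\cB_r$. Both assertions follow, the second by another induction on the degree.

If $r\le p$, then $\cM_r$ consists of the bases of level $r$. Every element of $\cP_r$ is classical when $r<p$. When $r=p$, it differs from a classical polynomial by $|\lambda|/p^2$ for a limit linear form $\lambda$, and $|\lambda|/p^2\in\cB_p$. So the claim holds for $r\le p$.

Let $r>p$ and $r'=r-p+1\ge2$. The list $\cM_r$ consists of the bases of level $r$ and a remaining list $\cM_r'$. By the definition of the $k_j$, multiplication by $p$ maps $\cM_r'$ bijectively onto $\cM_{r'}$. Suppose that an integer combination of $\cM_r$ lies in $\cB_r$. Multiplying by $p$ and using Lemma~\ref{lem:timesp} and induction, we see that the coefficients on $\cM_r'$ are divisible by $p$. By regularity, so are the others.

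Finally let $P\in\cP_r$. By induction, $pP=pM+B$ with $M$ an integer combination of $\cM_r'$ and $B\in\cB_{r'}$. Theorem~\ref{thm:TZ}(c) gives $B=pB'$ with $B'\in\cB_r$. Then $P-M-B'$ is classical, so modulo $\cB_r$ it is a combination of the bases of level $r$.
\end{proof}

For finite $J\subseteq I$, write $P_J=(P_i)_{i\in J}$, $G_J=\prod_{i\in J}G_{j(i)}$, and $\cQ_J(U)=\prod_{i\in J}\cQ_{j(i)}(U)$. If $t\colon U\to\bV$ is a limit affine map, then $P_J\circ t$ is an element of the finite group $\cQ_J(U)$.

\begin{lemma}\label{lem:equid}
Let $P_J$ be a finite regular system and let $t\colon U\to\bV$ be a uniformly random affine map.
\begin{enumerate}
\item[(a)] $P_J\circ t$ is uniformly distributed on $\cQ_J(U)$. In particular, it attains every value.
\item[(b)] Let $\kappa$ be a non-trivial character of $\cQ_J(U)$ that is trivial on the constant maps. Then $\E_t\,g(t(u))\kappa(P_J\circ t)=0$ for every $u\in U$ and every $1$-bounded limit function $g$.
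\end{enumerate}
\end{lemma}

\begin{proof}
For (a) it suffices to show that $\E_t\,\kappa(P_J\circ t)=0$ for every non-trivial character $\kappa$. We treat both parts together. Translate so that the point in (b) is $0$, identify $U$ with $\F_p^m$, and write $t(u)=x+\sum_au_ah_a$.

For $\alpha\in\{0,\ldots,p-1\}^m$, put $|\alpha|=\sum_a\alpha_a$ and $\Delta_h^\alpha=\prod_a\Delta_{h_a}^{\alpha_a}$, and let $\Delta^\alpha$ be the corresponding operator on $U$ in the coordinate directions. The functionals $\pi\mapsto\Delta^\alpha\pi(0)$ are related to the point evaluations by a unitriangular integer matrix. Hence
\[\kappa(\pi)=e\Big(\sum_{i,\alpha}b_{i,\alpha}\Delta^\alpha\pi_i(0)\Big)\]
for some integers $b_{i,\alpha}$. Delete the terms with $p^{k_{j(i)}+1}\mid b_{i,\alpha}$. Give each other term the weight $r_{j(i)}(s)$, where $p^s$ is the exact power of $p$ dividing $b_{i,\alpha}$, and delete it if $|\alpha|$ exceeds its weight. The deleted terms vanish identically on $\cQ_J(U)$, so some terms remain. In case (b), none of them has $\alpha=0$.

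Let $r$ be the largest remaining weight, and among the terms of weight $r$ choose one with $|\alpha|$ minimal. Fix this $\alpha$. We have $\kappa(P_J\circ t)=e(\Psi(x,h))$, where
\[\Psi(x,h)=\sum_{i,\beta}b_{i,\beta}\Delta_h^\beta P_i(x),\]
summed over the remaining terms, has degree at most $r$ on $\bV^{m+1}$. Let $H_1,\ldots,H_r$ consist of $\alpha_a$ copies of the $h_a$-coordinate subspace for each $a$, followed by $r-|\alpha|$ copies of the $x$-coordinate subspace. For any $R$ of degree at most $r$, the $r$-th derivative of $R(x+\sum_au_ah_a)$ restricted to $H_1\times\cdots\times H_r$ is $u^\alpha D^rR$. Therefore
\begin{equation}\label{eq:restrict}
D^r\big(\Delta_h^\beta R(x)\big)\big|_{H_1\times\cdots\times H_r}=(\Delta^\beta u^\alpha)(0)\,D^rR.
\end{equation}
The coefficient is zero unless $\beta\le\alpha$ coordinatewise, and for $\beta=\alpha$ it is $\alpha!=\prod_a\alpha_a!\ne0$ in $\F_p$. Terms of weight less than $r$ contribute nothing to $D^r\Psi$. By the choice of $\alpha$, the restriction of $D^r\Psi$ is thus $D^r(\alpha!\sum_ib_{i,\alpha}P_i)$, where the sum is over the terms $(i,\alpha)$ of weight $r$.

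This polynomial is a non-trivial combination of $\cM_r$. By Lemma~\ref{lem:regular} and Theorem~\ref{thm:TZ}(b), the restricted form has bias $0$. Now apply Lemma~\ref{lem:CS}(a), noting that in case (b) the function $g(x)$ is invariant under $H_1$.
\end{proof}

The \textbf{characters} of a regular system are the functions $\chi=e(\sum_ib_iP_i)$, where $b_i\in\Z/p^{k_{j(i)}+1}\Z$ and only finitely many $b_i$ are non-zero. They are orthonormal, by Lemma~\ref{lem:equid} with $U=0$. For a $1$-bounded limit function $f$, put $f_J=\sum_\chi\langle f,\chi\rangle\chi$, summed over the characters of $P_J$. This is the conditional expectation of $f$ given $P_J$, so it is $1$-bounded.

\begin{lemma}\label{lem:approx}
For every complete regular system, every $1$-bounded limit function $f$, and every $\eta>0$, there is a finite $J$ with $\|f-f_J\|_{U^{d+1}}\le\eta$.
\end{lemma}

\begin{proof}
Given $\epsilon>0$, Bessel's inequality provides a finite $J$ such that the sum of $|\langle f,\chi\rangle|^2$ over all characters other than those of $P_J$ is at most $\epsilon^2$. For $P\in\cP_d$, completeness shows that $e(P)$ is a finite combination of characters, with coefficient vector of $\ell^2$-norm $1$. Hence $|\langle f-f_J,e(P)\rangle|\le\epsilon$. Take $\epsilon$ small and apply Theorem~\ref{thm:TZ}(a) to $(f-f_J)/2$.
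\end{proof}

\section{Isolating configurations}\label{sec:isolating}

Fix a polynomial class $\cC$ of degree $d$. We first identify the part of a polynomial of level $j$ that $\cC$ cannot see. Let $\Gamma_j$ be the set of maps $\gamma\colon G_j\to\U_d$ such that $\gamma\circ\phi\in\cC(U)$ for every $U$ and every $\phi\in\cQ_j(U)$. Let
\[N_j=\{a\in G_j:\gamma(\cdot+a)=\gamma\text{ for all }\gamma\in\Gamma_j\}.\]
This is a cyclic group; fix a generator $a_j$. For a finite regular system put $N_J=\prod_{i\in J}N_{j(i)}$.

\begin{lemma}\label{lem:invisible}
Let $P_J$ be a finite regular system.
\begin{enumerate}
\item[(a)] Every complex-valued function of $P_J\bmod N_J$ is a finite linear combination of phases $e(g)$ with $g\in\cC(\bV)$.
\item[(b)] If $g\in\cC(\bV)$ and $g=F(P_J)$ for some $F\colon G_J\to\U_d$, then $F$ is invariant under translation by $N_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
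(a) Since $\cQ_j(U)$ contains the constants, $\Gamma_j$ is closed under translation. So if $\gamma(a)=\gamma(a')$ for all $\gamma\in\Gamma_j$, then $a-a'\in N_j$. Thus $P_J\bmod N_J$ is determined by the finitely many functions $\gamma\circ P_i\in\cC(\bV)$, where $i\in J$ and $\gamma\in\Gamma_{j(i)}$. Take a Fourier expansion in these functions, and use that $\cC(\bV)$ is a group.

(b) Fix all arguments of $F$ except the $i$-th, and call the resulting function $\gamma$. Let $\phi\in\cQ_{j(i)}(U)$. By Lemma~\ref{lem:equid}(a), there is a limit affine map $t$ for which $P_i\circ t=\phi$ and the other coordinates of $P_J\circ t$ are the fixed constants. Then $\gamma\circ\phi=g\circ t\in\cC(U)$. Hence $\gamma\in\Gamma_{j(i)}$, and $\gamma$ is $N_{j(i)}$-invariant.
\end{proof}

\begin{definition}
A finite list $(u_\nu)$ of points of $U$, with repetitions allowed, is \textbf{isolating} at the index $\nu_0$ if for each $j\in[d]$ there is $\phi_j\in\cQ_j(U)$ with
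\[\phi_j(u_{\nu_0})=a_j\qquad\text{and}\qquad\phi_j(u_\nu)=0\quad(\nu\ne\nu_0).\]
\end{definition}

A list with one entry is isolating, as witnessed by constants. The next proposition is the heart of the paper. It replaces each point of an isolating list by a parity check for $\cC$, uniformly in the point and without losing isolation.

\begin{proposition}\label{prop:step}
Let $(u_\nu)$ be a list in $U$ that is isolating at $\nu_0$. Then there are a space $U'$ and affine maps $A_1,\ldots,A_\ell\colon U\to U'$, with $\ell\ge2$, such that
\begin{enumerate}
\item[(i)] $\sum_{l=1}^\ell g(A_lu_\nu)=0$ for every $\nu$ and every $g\in\cC(U')$;
\item[(ii)] the list $(A_lu_\nu)_{\nu,l}$ is isolating at $(\nu_0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi_1,\ldots,\phi_d$ witness the isolation. For $n\ge1$, let $V_n$ have coordinates $x^{(j)}_{a,b}$ with $j\in[d]$, $a\in[n]$, and $b\in[j]$. Define
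\[\psi_{j,n}(x)=\frac1{p^{k_j+1}}\sum_{a=1}^n\prod_{b=1}^j|x^{(j)}_{a,b}|.\]
By Lemma~\ref{lem:basic}, $\psi_{j,n}\in\cQ_j(V_n)$. The $j$-th derivative of its base is a direct sum of $n$ copies of a fixed non-zero multilinear form, so its bias tends to $0$. Hence the ultralimits $\psi_1,\ldots,\psi_d$ form a regular system with one member at each level. Put
\begin{align*}
\Omega_{0,n}&=\{A\in\Aff(U,V_n):\psi_{j,n}\circ A=0\text{ for all }j\},\\
\Omega_{1,n}&=\{A\in\Aff(U,V_n):\psi_{j,n}\circ A=\phi_j\text{ for all }j\}.
\end{align*}
The first set contains the zero map. By Lemma~\ref{lem:equid}(a), the second is non-empty for all $n$ in a member of the ultrafilter. Let $\cH_n$ be the finite group of functions on $\Aff(U,V_n)$ of the form
\[H(A)=\sum_\nu g_\nu(Au_\nu),\qquad g_\nu\in\cC(V_n).\]

We claim that for some $n$ with $\Omega_{1,n}\ne\emptyset$, every $H\in\cH_n$ that vanishes on $\Omega_{0,n}$ also vanishes on $\Omega_{1,n}$. Suppose not, and take an ultralimit of counterexamples. This gives $g_\nu\in\cC(\bV)$ and a limit affine map $A^*$ with $\psi_j\circ A^*=\phi_j$ for all $j$, such that $H(A)=\sum_\nu g_\nu(Au_\nu)$ is non-zero at $A^*$ but vanishes whenever $\psi_j\circ A=0$ for all $j$.

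By Lemma~\ref{lem:regular}, there is a finite regular system $P_J$ that includes $\psi_1,\ldots,\psi_d$ and for which each $g_\nu$ has the form $F_\nu(P_J)$. In the tuple $P_J\circ A^*\in\cQ_J(U)$, replace the coordinates $\psi_j\circ A^*=\phi_j$ by $0$ and leave the others unchanged. By Lemma~\ref{lem:equid}(a), the new tuple equals $P_J\circ A$ for some limit affine map $A$, and then $H(A)=0$. But $\phi_j(u_\nu)\in N_j$ for all $j$ and $\nu$, so
\[P_J(A^*u_\nu)-P_J(Au_\nu)\in N_J\qquad\text{for every }\nu.\]
Lemma~\ref{lem:invisible}(b) now gives $g_\nu(A^*u_\nu)=g_\nu(Au_\nu)$ for every $\nu$. Thus $H(A^*)=0$, a contradiction.

Fix $n$ as in the claim, put $U'=V_n$, and choose $A_1\in\Omega_{1,n}$. Evaluation at $A$ is an element $\mathrm{ev}_A$ of the dual group of $\cH_n$. By the claim and duality for finite abelian groups, $-\mathrm{ev}_{A_1}$ lies in the subgroup generated by $\{\mathrm{ev}_A:A\in\Omega_{0,n}\}$. In a finite group, every element of the subgroup generated by a non-empty set is a non-empty sum of elements of that set. So there are $A_2,\ldots,A_\ell\in\Omega_{0,n}$, not necessarily distinct, with $\sum_{l=1}^\ell H(A_l)=0$ for all $H\in\cH_n$. Taking $H(A)=g(Au_\nu)$ gives (i). The polynomials $\psi_{j,n}$ witness (ii).
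\end{proof}

\section{Construction and analysis of the test}\label{sec:test}

Theorem~\ref{thm:main} is the special case of the following result in which $\cC$ is the class of classical polynomials of degree at most $d$.

\begin{theorem}\label{thm:class}
For every polynomial class $\cC$ of degree $d\ge1$ there is a linear forms average $T$, with $q$ queries, such that $T(f)\ge\|f\|_\cC^q$ for all $f$. Moreover, for every $\delta>0$ there is $\epsilon>0$ such that every $1$-bounded $f$ with $T(f)\ge\delta$ has $\|f\|_\cC\ge\epsilon$.
\end{theorem}

Start with the one-entry list in $U_0=0$, and apply Proposition~\ref{prop:step} $d$ times. This gives spaces $U_1,\ldots,U_d$ and affine maps $A_{i,l}\colon U_{i-1}\to U_i$ for $i\in[d]$ and $l\in[\ell_i]$. For $\nu=(l_1,\ldots,l_d)\in\prod_i[\ell_i]$, put $u_{\nu,0}=0$ and $u_{\nu,i}=A_{i,l_i}u_{\nu,i-1}$. The list $(u_{\nu,d})$ is isolating at $\nu_0=(1,\ldots,1)$.

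Choose $z_{i,l}\in\Aff(U_{i-1},V)$ and $y^+,y^-\in\Aff(U_d,V)$ independently and uniformly. Define
\begin{equation}\label{eq:T}
x_\nu^\pm=\sum_{i=1}^dz_{i,l_i}(u_{\nu,i-1})+y^\pm(u_{\nu,d}),\qquad T(f)=\E\prod_\nu f(x_\nu^+)\overline{f(x_\nu^-)}.
\end{equation}

\begin{lemma}\label{lem:shape}
$T$ is a linear forms average with $q=2\ell_1\cdots\ell_d$ queries. Its set $S=S^+\cup S^-\subseteq W$ satisfies the hypothesis of Lemma~\ref{lem:CS}(b) at every point, and it is isolating at a point $w_0\in S^+$.
\end{lemma}

\begin{proof}
In coordinates, $(z,y^+,y^-)$ is a uniform element $\xi\in V^m$. We have $x_\nu^\pm=w_\nu^\pm\cdot\xi$ for vectors $w_\nu^\pm\in W=\F_p^m$ that do not depend on $V$. Adding the same constant to every $z_{1,l}$ translates all the points $x_\nu^\pm$ by that constant. Hence $(x_\nu^\pm)$ has the same distribution as $(t(w_\nu^\pm))$ for a uniform $t\in\Aff(W,V)$.

The coordinate of $w_\nu^\pm$ that belongs to the constant term of $z_{i,l}$ is $1$ if $l_i=l$ and $0$ otherwise. Similarly, the coordinates that belong to the constant terms of $y^+$ and $y^-$ record the sign. So the points $w_\nu^\pm$ are distinct, and for each of them $d+1$ of these coordinates serve as the $\lambda_i$ in Lemma~\ref{lem:CS}(b).

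Finally, fix $\nu'\ne\nu_0$. Take $V=U_d$, let every $z_{i,l}$ be zero, let $y^+$ be the identity, and let $y^-$ be constantly $u_{\nu',d}$. For this $\xi$, the linear map $w\mapsto w\cdot\xi$ sends $w_\nu^+$ to $u_{\nu,d}$ and every $w_\nu^-$ to $u_{\nu',d}$. Composing it with the polynomials that isolate $\nu_0$ shows that $S$ is isolating at $w_0=w_{\nu_0}^+$.
\end{proof}

\begin{lemma}\label{lem:complete}
For every $f\colon V\to\C$, the number $T(f)$ is real and $T(f)\ge\|f\|_\cC^q$.
\end{lemma}

\begin{proof}
Let $F_0=f$, viewed as a function on $\Aff(U_0,V)=V$. Define $F_i$ on $\Aff(U_i,V)$, depending on $z$, by
\[F_i(t)=\prod_{l=1}^{\ell_i}F_{i-1}(z_{i,l}+t\circ A_{i,l}).\]
Then $F_d(y^\pm)=\prod_\nu f(x_\nu^\pm)$, so $T(f)=\E_z|\E_tF_d(t)|^2$.

For fixed $t$, the maps $z_{i,l}+t\circ A_{i,l}$ with $l\in[\ell_i]$ are independent and uniform. Thus the average of $\E_tF_i(t)$ over $z_{i,1},\ldots,z_{i,\ell_i}$ is $(\E F_{i-1})^{\ell_i}$. By the triangle inequality and Jensen's inequality, the numbers $m_i=\E_z|\E F_i|$ satisfy $m_i\ge m_{i-1}^{\ell_i}$. Therefore
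\begin{equation}\label{eq:mean}
T(f)\ge m_d^2\ge|\E f|^q.
\end{equation}

Now take $f=e(P)$ with $P\in\cC(V)$. We claim that $F_i(t)=e(\sum_uQ_u(t(u)))$, where $u$ runs over the entries of the $i$-th list and each $Q_u\in\cC(V)$ has degree at most $d-i$. The $Q_u$ may depend on $z$. This is clear for $i=0$. Suppose that it holds for $i-1$, and let $t\in\Aff(U_i,V)$. Proposition~\ref{prop:step}(i), applied to $Q_u\circ t\in\cC(U_i)$, gives $\sum_lQ_u(t(A_{i,l}u))=0$. Hence
\[\sum_lQ_u\big(z_{i,l}(u)+t(A_{i,l}u)\big)=\sum_l\big(\Delta_{z_{i,l}(u)}Q_u\big)\big(t(A_{i,l}u)\big).\]
Each derivative on the right lies in $\cC(V)$ and has degree at most $d-i$. This proves the claim.

In particular, when $f=e(P)$ the function $F_d$ is, for each $z$, a constant of modulus $1$. Since $f\mapsto F_d$ is multiplicative, it follows that $T(fe(-P))=T(f)$ for all $f$ and all $P\in\cC(V)$. Now apply \eqref{eq:mean} to $fe(-P)$.
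\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Only the last assertion remains. If it fails, taking an ultralimit gives a $1$-bounded limit function $f$ with $T(f)\ge\delta$ and $\|f\|_\cC=0$. Choose a complete regular system. By Lemma~\ref{lem:approx}, there is a finite $J$ with $\|f-f_J\|_{U^{d+1}}\le\delta/(2q)$. Replace $f$ by $f_J$ in one factor of $T$ at a time. Lemmas~\ref{lem:CS}(b) and~\ref{lem:shape} then give $T(f_J)\ge\delta/2$.

Write $f_J=F(P_J)$. By Lemma~\ref{lem:invisible}(a), $f$ is orthogonal to every function of $P_J\bmod N_J$. Hence $F$ has mean zero on every coset of $N_J$ in $G_J$. By Lemma~\ref{lem:equid}(a),
\[T(f_J)=\E_{\pi\in\cQ_J(W)}\prod_{w\in S^+}F(\pi(w))\prod_{w\in S^-}\overline{F(\pi(w))}.\]
Since $S$ is isolating at $w_0$, for each $a\in N_J$ there is $\pi_a\in\cQ_J(W)$ that equals $a$ at $w_0$ and vanishes on the rest of $S$. Replace $\pi$ by $\pi+\pi_a$ and average over $a\in N_J$. The factor at $w_0$ becomes $\E_{a\in N_J}F(\pi(w_0)+a)=0$, and the others do not change. So $T(f_J)=0$, a contradiction.
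\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RM}]
The acceptance probability is $\frac1p+\frac1p\sum_{a\in\F_p^\times}T(e_p(aF))$. Each summand equals $1$ when $F$ is a polynomial of degree at most $d$. If $F$ agrees with such a polynomial $P$ on a fraction $1/p+\epsilon$ of $V$, then $\frac1p\sum_{a\ne0}|\E\,e_p(a(F-P))|\ge\epsilon$. The lower bound follows from Theorem~\ref{thm:main}(i) and Jensen's inequality.

Conversely, if the test accepts with probability at least $1/p+\delta$, then $T(e_p(aF))\ge\delta$ for some $a\ne0$. By Theorem~\ref{thm:main}(ii), $|\E\,e_p(a(F-P))|\ge\epsilon(p,d,\delta)$ for some classical $P$ of degree at most $d$. Then $F-P$ takes some value with probability at least $1/p+\epsilon(p,d,\delta)/(2p)$, and we add that value to $P$.
\end{proof}

\section{Polynomial bounds for cubics over \texorpdfstring{$\F_2$}{F2}}\label{sec:cubic}

Let $p=2$ and $d=3$, let $\cC$ be the class of classical cubics, and let $T,W,S,w_0$ be as in Section~\ref{sec:test}. We use two quantitative results.

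\begin{theorem}[{\cite[Theorem 1.1]{GP26}}]\label{thm:GP}
If $f\colon\F_2^n\to\C$ is $1$-bounded and $\|f\|_{U^4}\ge\eta>0$, then $|\E\,fe(P)|\ge(\eta/2)^{O(1)}$ for some $P\in\Poly_{\le3}(\F_2^n\to\R/\Z)$.
\end{theorem}

\begin{theorem}[{\cite{AKZ21,CM22}; see also \cite[Theorem 1.2]{Lam24}}]\label{thm:slice}
A trilinear form on an $\F_2$-vector space $V$ with bias at least $\eta>0$ has slice rank $O(\log(2/\eta))$. In particular, it vanishes on $V_1^3$ for some $V_1\le V$ of codimension $O(\log(2/\eta))$.
\end{theorem}

Here $G_2=\U_2$ and $\cQ_2(U)=\Poly_{\le3}(U\to\U_2)$. We first check that $1/2\in N_2$. Let $\gamma\in\Gamma_2$ and $a\in\U_2$. The function $\gamma(a+(|x_1||x_2|+|x_3||x_4|)/4)$ is a classical cubic on $\F_2^4$, so its values sum to zero. The integer $|x_1||x_2|+|x_3||x_4|$ takes the values $0,1,2$ with multiplicities $9,6,1$. Hence $\gamma(a)=\gamma(a+1/2)$.

Identify $W$ with $\F_2^m$, and for $\alpha\subseteq[m]$ put $w^\alpha=\prod_{a\in\alpha}|w_a|$. Since $S$ is isolating, some cubic $W\to\U_2$ equals $1/2$ at $w_0$ and vanishes on the rest of $S$. By Lemma~\ref{lem:basic}, there are therefore integers $b_\alpha$, even when $|\alpha|=3$, with
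\begin{equation}\label{eq:rho}
\sum_{|\alpha|\le3}b_\alpha w^\alpha\equiv2\cdot\mathbf 1_{w=w_0}\pmod4\qquad(w\in S).
\end{equation}

\begin{lemma}\label{lem:lowrank}
Let $P_w\in\Poly_{\le3}(V\to\R/\Z)$ for $w\in S$, and suppose that $|\E_t\,e(\sum_wP_w(t(w)))|\ge\eta>0$. Then the bilinear form $\sum_{w\ne w_0}D^2(2P_w)$ vanishes on $V_2\times V_2$ for some $V_2\le V$ of codimension $O(\log(2/\eta))$.
\end{lemma}

\begin{proof}
Put $L=\log(2/\eta)$ and $R_\alpha=\sum_{w\in S}w^\alpha P_w$. Writing $t(w)=x+\sum_aw_ah_a$, we have
\[\sum_{w\in S}P_w(t(w))=\sum_{|\alpha|\le3}\Delta_h^\alpha R_\alpha(x).\]
Over $\F_2$, the coefficient in \eqref{eq:restrict} is $\mathbf 1_{\beta=\alpha}$. So Lemma~\ref{lem:CS}(a) gives the following for $r\in\{2,3\}$:
\begin{equation}\label{eq:biased}
\text{if }\deg R_\alpha\le r\text{ for all }|\alpha|\le3,\text{ then }\bias D^rR_\alpha\ge\eta^{2^r}\text{ for all }|\alpha|\le r.
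\end{equation}
Take $r=3$ and apply Theorem~\ref{thm:slice}. There is $V_1\le V$ of codimension $O(L)$ on which all the forms $D^3R_\alpha$ with $|\alpha|\le3$ vanish.

By averaging over the cosets of $\Aff(W,V_1)$, we find $t_0\in\Aff(W,V)$ such that the polynomials $P_w'=P_w(t_0(w)+\cdot)|_{V_1}$ satisfy the hypothesis of the lemma on $V_1$. The forms $D^3P_w'$ and $D^2(2P_w')$ are the restrictions of $D^3P_w$ and $D^2(2P_w)$. Thus $R_\alpha'=\sum_ww^\alpha P_w'$ has degree at most $2$ for $|\alpha|\le3$. By \eqref{eq:biased} with $r=2$, the bilinear forms $D^2R_\alpha'$ with $|\alpha|\le2$ have rank $O(L)$.

By \eqref{eq:rho}, $\sum_{|\alpha|\le3}b_\alpha R_\alpha'-2P_{w_0}'$ is four times a cubic, so it has degree at most $1$. Also $2R_\alpha'$ has degree at most $1$ for $|\alpha|\le3$. It follows that
\[\sum_{w\ne w_0}D^2(2P_w')=D^2(2R_\emptyset')-D^2(2P_{w_0}')=-\sum_{|\alpha|\le2}b_\alpha D^2R_\alpha'.\]
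This form has rank $O(L)$. Let $V_2\le V_1$ be its kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
We first replace the copies of $f$ by cubic phases, using the device that Manners \cite{Man21} calls stashing. Suppose that $|\E_t\prod_{w\in S}f_w(t(w))|\ge\eta$ with each $f_w$ being $1$-bounded, and fix $w\in S$. The average equals $\E f_w\Phi$ for a $1$-bounded function $\Phi$ built from the other factors. Substituting $\overline\Phi$ for $f_w$ gives the value $\E|\Phi|^2\ge\eta^2$. So $\|\Phi\|_{U^4}\ge\eta^2$, by Lemmas~\ref{lem:CS}(b) and~\ref{lem:shape}. By Theorem~\ref{thm:GP}, we may replace $f_w$ by a cubic phase while keeping the average at least $(\eta/2)^{O(1)}$ in modulus.

Now assume that $T(f)\ge\delta$, and perform this replacement at each point of $S$, with $w_0$ last. We obtain cubics $P_w$ and $\eta=(\delta/2)^{O(1)}$ such that
\[\Big|\E_t\,f(t(w_0))\,e\Big(\sum_{w\ne w_0}P_w(t(w))\Big)\Big|\ge\eta\qquad\text{and}\qquad\Big|\E_t\,e\Big(\sum_{w\in S}P_w(t(w))\Big)\Big|\ge\eta.\]
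Fixing the linear part of $t$ in the first inequality, we get $|\E fe(P)|\ge\eta$ for a cubic of the form $P=\sum_{w\ne w_0}P_w(\cdot+v_w)$. By the second inequality and Lemma~\ref{lem:lowrank}, $D^2(2P)$ vanishes on a subspace $V_2$ of codimension $O(\log(2/\eta))$.

On each coset of $V_2$, the polynomial $2P$ has degree at most $1$. So $V$ is partitioned into affine subspaces of codimension $O(\log(2/\eta))$ on each of which $2P$ is constant. On one of them, say $X$, we have $|\E_{x\in X}f(x)e(P(x))|\ge\eta$. On $X$ the polynomial $P$ is a constant plus a classical cubic, which extends to a classical cubic $Q$ on $V$. Since $\mathbf 1_X$ is a convex combination of affine phases,
\[\|f\|_{\cl,3}\ge|\E f\mathbf 1_X(-1)^Q|\ge\eta|X|/|V|\ge(\delta/2)^{O(1)}.\qedhere\]
\end{proof}

\section{Classification of testable families}\label{sec:classification}

Fix $d$ and keep the notation of Section~\ref{sec:equidistribution}. A \textbf{shape} is a tuple $\sigma=(s_1,\ldots,s_d)$ with $0\le s_j\le k_j+1$. There are finitely many shapes, and each defines a polynomial class
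\[\cC_\sigma(V)=\sum_{j=1}^dp^{s_j}\cQ_j(V).\]
The shape of a character $e(\sum_{i\in J}b_iP_i)$ of a regular system is defined by letting $s_j$ be the largest $s\le k_j+1$ such that $p^s$ divides $b_i$ for all $i$ of level $j$. For this shape, $\sum_ib_iP_i\in\cC_\sigma(\bV)$, and $\pi\mapsto\sum_ib_i\pi_i$ maps $\cQ_J(U)$ onto $\cC_\sigma(U)$.

Given a family $\cD$, call $\sigma$ \textbf{visible} if, on some ultraproduct, some regular system has a character $\chi$ of shape $\sigma$ with $\|\chi\|_\cD>0$.

\begin{lemma}\label{lem:visible}
If $\sigma$ is visible, there is $c>0$ such that $\|f\|_\cD\ge c\|f\|_{\cC_\sigma}$ for every $U$ and every $f\colon U\to\C$.
\end{lemma}

\begin{proof}
Choose $R=\sum_{i\in J}b_iP_i$, with $e(R)$ of shape $\sigma$, and $g\in\cD(\bV)$ such that $c_0=\langle g,e(R)\rangle\ne0$. Fix $U$ and $Q\in\cC_\sigma(U)$. For a uniformly random affine map $t\colon U\to\bV$, let $E$ be the event that $R\circ t-Q$ is constant.

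This event is determined by $P_J\circ t$ and is unaffected by adding a constant map to $P_J\circ t$. It has positive probability by Lemma~\ref{lem:equid}(a). So $\mathbf 1_E-\Pr(E)$ is a linear combination of functions $\kappa(P_J\circ t)$ with $\kappa$ as in Lemma~\ref{lem:equid}(b). That lemma gives
\[\E\big[g(t(u))e(-R(t(u)))\,\big|\,E\big]=c_0\qquad\text{for every }u\in U.\]
On $E$, the number $\theta(t)=e(Q(u)-R(t(u)))$ does not depend on $u$. Hence $\E[\theta(t)\,g\circ t\mid E]=c_0e(Q)$ as functions on $U$. Since $\cD$ is closed under composition with affine maps, $|\langle f,g\circ t\rangle|\le\|f\|_\cD$ for every $t$. Therefore $|c_0|\,|\langle f,e(Q)\rangle|\le\|f\|_\cD$, and we may take $c=|c_0|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Assume (a), and let $d\ge1$ be at least the number of queries of each $\Lambda_i$. Any two distinct points are separated by an affine function, so Lemma~\ref{lem:CS}(b) gives $|\Lambda_i(f)-\Lambda_i(0)|\le\|f\|_{U^{d+1}}$ for $1$-bounded $f$. Taking $f'=0$ in the definition of testability gives (b).

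Assume (b), and let $\cD'$ be the union of the classes $\cC_\sigma$ over the visible shapes. By Lemma~\ref{lem:visible}, $\|f_n\|_\cD\to0$ implies $\|f_n\|_{\cD'}\to0$. If the converse fails, there is a $1$-bounded limit function $f$ with $\|f\|_{\cD'}=0$ and $\|f\|_\cD>0$. Choose a complete regular system. Every character $\chi$ with $\|\chi\|_\cD>0$ has a visible shape, so it is orthogonal to $f$. Thus $\|f_J\|_\cD=0$ for every finite $J$. By Lemma~\ref{lem:approx} and (b), applied to $(f-f_J)/2$, we can make $\|f-f_J\|_\cD$ arbitrarily small. Hence $\|f\|_\cD=0$, a contradiction. This proves (c).

Finally assume (c), and let $T_1,\ldots,T_m$ be the averages that Theorem~\ref{thm:class} provides for the classes in the union. For $1$-bounded $f_n$, we have $\|f_n\|_\cD\to0$ if and only if $T_i(f_n)\to0$ for every $i$. So there cannot be $1$-bounded sequences with $\|f_n\|_\cD\ge\epsilon>0$, $\|f_n'\|_\cD\to0$, and $T_i(f_n)-T_i(f_n')\to0$ for every $i$. This is (a).
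\end{proof}

\end{document}
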